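# The automorphism group of a free Burnside group is not finitely generated

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B(m,n)$ be the free Burnside group of rank $m$ and sufficiently large odd exponent $n$. We prove that for $m\ge3$ the group $\operatorname{Out}(B(m,n))$ maps onto an infinite elementary abelian group. In particular, neither $\operatorname{Aut}(B(m,n))$ nor $\operatorname{Out}(B(m,n))$ is finitely generated. For every $m\ge 2$ we exhibit an automorphism outside the normal closure of the Nielsen and power automorphisms. We also prove that an exponentially growing automorphism of a free group keeps its growth rate in all Burnside quotients of sufficiently large odd exponent, answering two questions of Coulon and Hilion.

## 1. Introduction

Let $F$ be the free group on $a_1,\dots,a_m$, with $2\le m<\infty$, and let $F^n$ be the subgroup generated by all $n$-th powers. The free Burnside group $B=B(m,n)=F/F^n$ is infinite for large odd $n$ [NA, Ol].

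The following is known about its automorphisms for such $n$.

- Cherepanov [Ch] found automorphisms of infinite order.
- Coulon [Co] found non-abelian free subgroups and free abelian subgroups in the image of $\operatorname{Out}(F)\to\operatorname{Out}(B)$.
- Atabekyan [At] proved that $\operatorname{Aut}(B)$ is a complete group.
- Coulon and Hilion [CH] proved that for every exponentially growing $\Phi\in\operatorname{Out}(F)$ there is a $\kappa$ such that $\Phi$ has infinite order in $\operatorname{Out}(B(m,\kappa n))$ for all large odd $n$.

The basic question of generation has remained open. Coulon and Sela [CS] proved that $\operatorname{Aut}(\Gamma/\Gamma^n)$ is finitely generated for large odd $n$ if $\Gamma$ is a non-elementary, torsion-free, freely indecomposable hyperbolic group with no essential root splitting. They point out that for free $\Gamma$ it is not known whether $\operatorname{Aut}(\Gamma/\Gamma^n)$ or $\operatorname{Out}(\Gamma/\Gamma^n)$ is finitely generated.

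There is an obvious candidate for a finite generating set: the Nielsen automorphisms, together with the *power automorphisms* $a_1\mapsto a_1^k$, $a_i\mapsto a_i$ for $i>1$, where $\gcd(k,n)=1$. Call the elements of the group they generate *tame*.

Throughout, $n$ is odd and at least $n_0$, an absolute constant.

**Theorem A.** *Let $m\ge3$. There are a prime $p$ and an epimorphism*
$$\operatorname{Out}(B(m,n))\longrightarrow\bigoplus_{\mathbb N}\mathbb Z/p$$
*that is trivial on all tame automorphisms. In particular, $\operatorname{Aut}(B(m,n))$ and $\operatorname{Out}(B(m,n))$ are not finitely generated, and neither is the normal closure of a finite subset.*

**Theorem B.** *For every $m\ge2$, the assignment*
$$a_m\mapsto (a_1a_ma_1^{-1}a_m^{-1})^{(n+1)/2}\,a_m,\qquad a_i\mapsto a_i\quad(i<m)$$
*defines an automorphism of $B(m,n)$ that is not in the normal closure of the tame automorphisms.*

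The proofs rest on a new rigidity property. Ol'shanskii presents $B$ by relations $A^n=1$, where $A$ runs over a set of words called *periods*. An automorphism sends each period to a conjugate of a $k$-th power of a period, for some unit $k$ modulo $n$. We show that $k=\pm1$ for all but finitely many periods (Theorem 3.1). Multiplying the numbers $k$ over an $\operatorname{Aut}(B)$-orbit of periods therefore gives a homomorphism to $(\mathbb Z/n)^\times/\{\pm1\}$. Using square roots of commutators, we construct automorphisms showing that infinitely many of these homomorphisms are non-trivial.

One of our lemmas also settles the growth problem raised in [CH]. For an outer automorphism $\Phi$ of a finitely generated group, put
$$\operatorname{gr}(\Phi)=\sup_x\ \limsup_{j\to\infty}\|\Phi^j(x)\|^{1/j},$$
where $\|\cdot\|$ is the length of a conjugacy class.

**Theorem C.** *Let $\Phi\in\operatorname{Out}(F)$ have $\operatorname{gr}(\Phi)>1$. For all odd $n$ that are sufficiently large in terms of $\Phi$, the induced element $\Phi_n\in\operatorname{Out}(B(m,n))$ satisfies $\operatorname{gr}(\Phi_n)=\operatorname{gr}(\Phi)$.*

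This answers the first two questions in [CH, §7.4] and removes the factor $\kappa$ from the main theorem of [CH].

We do not decide whether $\operatorname{Aut}(B(2,n))$ is finitely generated, and we do not treat even exponents.

**Notation.** We write $[x,y]=xyx^{-1}y^{-1}$, and $\sim$ for conjugacy. The image in $B$ of $w\in F$ is $\bar w$; the bar is omitted when the group is clear. Put $b=a_m$ and $F_0=\langle a_1,\dots,a_{m-1}\rangle$, and let $B_0\cong B(m-1,n)$ be the image of $F_0$ in $B$. Both retractions $F\to F_0$ and $B\to B_0$ that kill $b$ are denoted by $\rho$.

## 2. Periods

### 2.1. Partial Burnside groups

Put $H(0)=F$, and suppose that $H(i-1)$ has been defined. Call a word of length $i$ *simple* if it is not conjugate in $H(i-1)$ to a power of a shorter word. Choose a maximal set of simple words of length $i$, none of which is conjugate in $H(i-1)$ to another or to the inverse of another. These are the *periods of rank $i$*.

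Declare each of them, arbitrarily, to be *killed* or *spared*. Let $H(i)$ be the quotient of $H(i-1)$ by the relations $E^n=1$ for the killed periods $E$ of rank $i$. We call the direct limit $H$, with this presentation, a *partial Burnside group*. It maps onto $B$.

Maximality and induction on length give:

**(H1)** Every non-empty word $w$ is conjugate in $H$ to a power of a period of length at most $|w|$.

These presentations are a special case of those satisfying condition R in [Ol, §25]: relations of the first type are imposed for some periods, and there are no relations of the second type. We use two results about such presentations. The constants $s=100\zeta^{-1}$ and $d$ below, and the constant $\varepsilon$ in §2.2, come from the parameters of [Ol]. They do not depend on $m$, on $n$, or on the choices made.

**(H2)** [Ol, Theorems 26.4 and 26.5] A spared period has infinite order in $H$. The centralizer of every non-trivial element of $H$ is cyclic.

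**(H3)** [Ol, Lemma 25.21] Let $E$ be a killed period, let $s<|k|<n/2$, and let $y\in H$ satisfy $[E^k,y]\ne1$. Suppose that $[E^k,y]\sim A^l$, where $A$ is a period and, if $A$ is killed, $|l|<n/2$. Then $|l|\le s$, and $E^k$ is conjugate in $H$ to a word of length less than $d|A|$.

In [Ol], $k$ is positive and $y$ is shortest in $\langle E^k\rangle y\langle E^k\rangle$. These normalizations change the commutator only by conjugation and inversion. The case $H=B$ is also stated in [Os, Lemma 2.4].

If all periods are killed, then $H=B$ by (H1). Fix one such presentation of $B$ and let $\mathcal P$ be its set of periods. This presentation is aspherical, which gives:

**(H4)** [Ol, Theorem 31.1] The group $F^n/[F,F^n]$ is free abelian on the classes $e_A$ of the words $A^n$, for $A\in\mathcal P$.

**Lemma 2.1.** *Every $A\in\mathcal P$ has order $n$ in $B$. Every non-trivial $x\in B$ is conjugate to $A^k$ for a unique $A\in\mathcal P$ and a unique integer $k$ with $0<|k|<n/2$.*

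*Proof.* Existence follows from (H1). Suppose that $A^k\sim E^j$ in $B$, with $A,E\in\mathcal P$. In $F/[F,F^n]$ we then have $A^k=gE^jg^{-1}c$, with $c$ in the central subgroup $F^n/[F,F^n]$. Taking $n$-th powers gives $ke_A=je_E+nc$. By (H4), either $n$ divides both $k$ and $j$, or $A=E$ and $k\equiv j\pmod n$. Both assertions follow. ∎

In this situation we write
$$\operatorname{per}(x)=A,\qquad \operatorname{ex}(x)=k,\qquad h(x)=|A|.$$
Non-trivial powers of $x$ have the same period as $x$. By (H1),
$$h(\bar w)\le |w|\quad\text{whenever }\bar w\neq1. \tag{1}$$

### 2.2. Annular diagrams

We use graded diagrams over the fixed presentation of $B$, as in [Ol, §§13–19]; see [OO, §3.1] for a summary. "Cell" means cell of positive rank. The *type* of a diagram records the number of cells of each rank. Types are well-ordered lexicographically, higher ranks first, so removing a cell lowers the type. Freely reducing a boundary label does not change the type.

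Consider an annular diagram with contours $p$ and $q$, where $q$ is labelled $A^l$ with $A\in\mathcal P$ and $n\nmid l$. Call it *tight* if it has minimal type among the diagrams with the same label on $p$ and a label $A^{l'}$ on $q$, where $l'\equiv l\pmod n$. The next lemma collects standard consequences of [Ol].

**Lemma 2.2.** *Let $\Delta$ be tight.*

*(a) We have $|p|\ge|q|/2$.*

*(b) Suppose that the label of $p$ is cyclically reduced and that $\Delta$ has a cell. Then some cell, labelled $E^{\pm n}$ say, shares with $p$ an arc of length at least $\varepsilon n|E|$, across a contiguity subdiagram of rank $0$.*

*Proof.* By minimality, $\Delta$ is reduced and no cell is $A$-compatible with $q$ [Ol, §13]. So $\Delta$ is an A-map and $q$ is smooth [Ol, Lemmas 19.4 and 19.5]. Part (a) follows from [Ol, Theorem 17.1].

For (b) we follow the proof of [Ol, Theorem 16.2]. By [Ol, Corollary 16.2], some cell has contiguity degrees to $p$ and $q$ with sum greater than $1-\gamma$. The degree to a smooth section is less than $\frac12+\alpha$ [Ol, Lemma 15.8], and the parameters satisfy $\frac12+\alpha+\varepsilon<1-\gamma$. So the degree to $p$ exceeds $\varepsilon$.

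Among all contiguity subdiagrams of a cell $\pi$ to $p$ of degree at least $\varepsilon$, choose one, $\Gamma$, with fewest cells. Both bonds defining $\Gamma$ are $0$-bonds, since otherwise the principal cell of a bond would give a smaller choice. Hence the side arcs of $\Gamma$ have length zero.

Suppose that $\Gamma$ has a cell. By [Ol, Corollary 16.1], some cell of $\Gamma$ has degrees to the two remaining arcs with sum greater than $1-\gamma$. The arc on $\partial\pi$ is smooth, so this cell has degree greater than $\varepsilon$ to $p$. This again gives a smaller choice. Thus $\Gamma$ has rank $0$. ∎

Fix an integer $L>\max\{s,2d\}$. We take $n_0$ large enough that the cited results hold, $n>2L^2$, and $\varepsilon n\ge3$. Call $x\in B$ *thick* if $x\neq1$ and $|\operatorname{ex}(x)|\ge L$.

**Lemma 2.3.** *If $x\in B$ is thick and $[x,y]\ne1$, then $h([x,y])>h(x)$ and $[x,y]^L$ is thick.*

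*Proof.* Write $x\sim E^k$ and $[x,y]\sim A^l$ as in Lemma 2.1. By (H3), $0<|l|<L$. Thus $L\le|lL|<n/2$, and $[x,y]^L$ is thick.

Also, $E^k$ is conjugate to a word $W$ with $|W|<d|A|$. Apply Lemma 2.2(a) to a tight diagram for this conjugacy. Since $k$ has the least absolute value in its residue class, we get $|W|\ge|k||E|/2>d|E|$. Hence $|A|>|E|$. ∎

**Lemma 2.4.** *Let $u,v\in B_0$ be non-trivial. There are $U,V\in F_0$ representing $u,v$ such that $UbVb^{-1}$ is conjugate in $F$ to $A^{\pm1}$ for some $A\in\mathcal P$.*

*Proof.* First, $ubvb^{-1}\ne1$. Otherwise, applying $\rho$ gives $v=u^{-1}$, so $u$ commutes with $b$. The centralizer of $b$ is $\langle b\rangle$ by (H2), so $u=\rho(u)=1$, a contradiction.

Put $A=\operatorname{per}(ubvb^{-1})$. Consider all annular diagrams in which $q$ is labelled by a power of $A$ and $p$ is labelled $UbVb^{-1}$, where $U,V$ are reduced words in $F_0$ representing $u,v$. Choose one of minimal type. It is tight.

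Suppose that it has a cell, and take the cell given by Lemma 2.2(b). The common arc contains at least three periods, whereas $p$ contains only two letters $b^{\pm1}$. So $E\in F_0$, and the arc lies inside $U$ or inside $V$. Cutting off the cell replaces that word by another word in $F_0$ with the same image in $B$. This lowers the type, a contradiction.

Thus there are no cells, and $UbVb^{-1}$ is conjugate in $F$ to a power of $A$. It is cyclically reduced and contains the letter $b$ exactly once, so it is not a proper power. ∎

## 3. Rigidity of periods

Put $\mathbb U=(\mathbb Z/n)^\times/\{\pm1\}$. For $\varphi\in\operatorname{Aut}(B)$ and $A\in\mathcal P$, define
$$\varphi\cdot A=\operatorname{per}(\varphi(A)),\qquad \mu(\varphi,A)=\text{the class of }\operatorname{ex}(\varphi(A))\text{ in }\mathbb U.$$
The exponent is a unit because $\varphi(A)$ has order $n$. By Lemma 2.1, this defines an action of $\operatorname{Aut}(B)$ on $\mathcal P$, we have $\operatorname{per}(\varphi(x))=\varphi\cdot\operatorname{per}(x)$ for $x\ne1$, and
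$$\mu(\varphi\psi,A)=\mu(\varphi,\psi\cdot A)\,\mu(\psi,A). \tag{2}$$

**Theorem 3.1.** *For every $\varphi\in\operatorname{Aut}(B)$, we have $\mu(\varphi,A)=1$ for all but finitely many $A\in\mathcal P$.*

To prove this, we attach to each period $A$ a cover of $B$ in which $A$ has infinite order. Call $w\in F$ *$A$-foreign* if $\bar w\ne1$ and $\operatorname{per}(\bar w)\ne A$. Put
$$G_A=F\big/\big\langle\!\big\langle\, w^n : w\text{ is $A$-foreign}\,\big\rangle\!\big\rangle,\qquad K_A=\ker(G_A\to B).$$
Every element of $\mathcal P\setminus\{A\}$ is $A$-foreign. Hence
$$K_A\text{ is the normal closure of }A^n\text{ in }G_A. \tag{3}$$

**Lemma 3.2.**

*(a) If $H$ is a partial Burnside group in which every $A$-foreign period is killed, then $F\to H$ factors through $G_A$.*

*(b) The group $G_A$ has a partial Burnside presentation whose periods of rank at most $|A|$ are those of $B$, and whose killed periods are exactly the $A$-foreign ones. In particular, $A$ is its only spared period of rank at most $|A|$.*

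*Proof.* (a) Let $w$ be $A$-foreign. By (H1), $w\sim E^k$ in $H$ for some period $E$ of $H$. The same relation holds in $B$, so $E$ is $A$-foreign. Therefore $E$ is killed, and $w^n=1$ in $H$.

(b) Construct a partial Burnside group $H$ by killing, in each rank, exactly the $A$-foreign periods. All periods of $B$ of rank less than $|A|$ are $A$-foreign. So we can choose the same periods as for $B$ up to and including rank $|A|$. All defining relations of $H$ hold in $G_A$, and (a) gives the converse. ∎

We fix such a presentation for each $G_A$. It may have many spared periods, but $A$ can be recognized among them.

**Lemma 3.3.** *If $x\in G_A$ and the normal closure of $x^n$ is $K_A$, then $x$ is conjugate in $G_A$ to a non-zero power of $A$.*

*Proof.* By (H2), $A^n\ne1$ in $G_A$. So $K_A\neq1$ and $x^n\ne1$. By (H1), $x\sim E^k$ for some $k\neq0$ and some spared period $E$ of $G_A$. Then $|E|\ge|A|$.

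Suppose that $E\ne A$. Construct a partial Burnside group $H$ as follows.

- In ranks at most $|E|$, use the same periods and the same decisions as for $G_A$, except that $E$ is now killed.
- In all higher ranks, kill every period.

Every spared period of $H$ is a spared period of $G_A$, so it is not $A$-foreign. By Lemma 3.2(a), $H$ is a quotient of $G_A$. The element $x^n$ dies in $H$, so $K_A$ does too. But $A$ is a spared period of $H$, so $A^n\ne1$ in $H$ by (H2). This is a contradiction. ∎

Let $f$ be an endomorphism of $F$ that lifts $\varphi\in\operatorname{Aut}(B)$. It sends $A$-foreign elements to $(\varphi\cdot A)$-foreign elements. So it induces a homomorphism $G_A\to G_{\varphi\cdot A}$, which we also call $f$.

**Lemma 3.4.** *Let $f,g\in\operatorname{End}(F)$ lift $\varphi,\varphi^{-1}$, and put $A'=\varphi\cdot A$. Suppose that for all $i$ we have $gf(a_i)=a_i$ in $G_A$ and $fg(a_i)=a_i$ in $G_{A'}$. Then $\mu(\varphi,A)=1$.*

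*Proof.* The maps $f\colon G_A\to G_{A'}$ and $g\colon G_{A'}\to G_A$ are inverse isomorphisms, and $f(K_A)=K_{A'}$. By (3) and Lemma 3.3, there are non-zero integers $k,l$ with $f(A)\sim (A')^k$ and $g(A')\sim A^l$. Thus $A\sim A^{kl}$ in $G_A$.

By (H2), $A$ and $A^{kl}$ have the same centralizer, and it is infinite cyclic. An element conjugating $A$ to $A^{kl}$ normalizes this centralizer, so it acts on it by $\pm1$. Hence $kl=\pm1$, and $k=\pm1$. ∎

*Proof of Theorem 3.1.* Choose lifts $f,g$ of $\varphi,\varphi^{-1}$. The $2m$ elements $gf(a_i)a_i^{-1}$ and $fg(a_i)a_i^{-1}$ lie in $F^n$. So they lie in the normal closure of $\{E^n:E\in S\}$ for some finite $S\subset\mathcal P$. Lemma 3.4 applies whenever $A\notin S$ and $\varphi\cdot A\notin S$. ∎

For an $\operatorname{Aut}(B)$-orbit $\mathcal O\subset\mathcal P$, we can now define
$$\chi_{\mathcal O}(\varphi)=\prod_{A\in\mathcal O}\mu(\varphi,A)\in\mathbb U.$$
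Let $\mathcal O_{\rm prim}$ be the orbit of $\operatorname{per}(a_1)$.

**Corollary 3.5.** *The maps $\chi_{\mathcal O}$ define a homomorphism*
$$\chi\colon\operatorname{Aut}(B)\longrightarrow\bigoplus_{\mathcal O\ne\mathcal O_{\rm prim}}\mathbb U.$$
*It is trivial on tame automorphisms, and in particular on inner ones.*

*Proof.* Each $\chi_{\mathcal O}$ is a homomorphism by (2). The values of $\chi$ have finite support by Theorem 3.1.

If $\varphi$ lifts to an automorphism of $F$, then Lemma 3.4 applies to every $A$. For a power automorphism, use the lifts $a_1\mapsto a_1^k$ and $a_1\mapsto a_1^{k'}$, where $kk'\equiv1\pmod n$. If $A\notin\mathcal O_{\rm prim}$, then $a_1^n=1$ in both $G_A$ and $G_{\varphi\cdot A}$, so Lemma 3.4 applies again. ∎

## 4. Square-root automorphisms

Let $u,x,t$ be elements of any group, and put $y=tx$ and $z=t^{-1}u$. Then
$$t^2=[u,x]\iff z^2=yuy^{-1}u, \tag{4}$$
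because both equations are equivalent to $xux^{-1}=t^{-2}u$.

This is the algebraic form of Dyck's theorem that a torus with a crosscap is a Klein bottle with a crosscap. Adjoining a square root does not change a Burnside quotient of odd exponent, a fact used in [CS]. So (4) gives a change of basis in $B$.

To make this explicit, put $e=(n+1)/2$. Let $u\in B_0$ and let $U\in F_0$ represent $u$. Define endomorphisms $f,g$ of $F$, fixing $F_0$ pointwise, by
$$f(b)=(bUb^{-1}U)^e\,U^{-1}b,\qquad g(b)=[U,b]^e\,b.$$

**Lemma 4.1.** *The following statements hold in every quotient of $F$.*

*(a) If $[U,b]^n=1$, then $z=[U,b]^{-e}U$ satisfies $z^2=g(bUb^{-1}U)$. If moreover $z^n=1$, then $gf(b)=b$.*

*(b) If $(bUb^{-1}U)^n=1$, then $t=U(bUb^{-1}U)^{-e}$ satisfies $t^2=f([U,b])$. If moreover $t^n=1$, then $fg(b)=b$.*

*Proof.* (a) Put $t=[U,b]^e$, so that $t^2=[U,b]$. Apply (4) with $x=b$ and $y=tb=g(b)$ to get the formula for $z^2$. If $z^n=1$, then
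$$gf(b)=z^{2e}U^{-1}g(b)=zU^{-1}tb=b.$$

(b) The element $z=t^{-1}U=(bUb^{-1}U)^e$ satisfies $z^2=bUb^{-1}U$. Apply (4) with $y=b$ and $x=t^{-1}b=f(b)$ to get the formula for $t^2$. If $t^n=1$, then
$$fg(b)=t^{2e}f(b)=tf(b)=b.\qquad∎$$

In particular, $f$ and $g$ induce mutually inverse automorphisms of $B$. We call them $\tau_u$ and $\sigma_u$ respectively. The map in Theorem B is $\sigma_{a_1}$.

For $u\ne1$, put
$$T_u=\operatorname{per}([u,b]),\qquad Z_u=\operatorname{per}(bub^{-1}u).$$
By Lemma 2.4 these are defined, and
$$[u,b]\sim T_u^{\pm1},\qquad bub^{-1}u\sim Z_u^{\pm1}\qquad\text{in }B. \tag{5}$$

**Lemma 4.2.** *Let $U\in F_0$ be any representative of $u\neq1$, and put $T=T_u$. Then $K_T$ is the normal closure of $[U,b]^n$ in $G_T$.*

*Proof.* By (5), $\rho(T)=1$ in $B$. Hence no non-trivial element of $B_0$ has period $T$. So $w^n=1$ in $G_T$ for every $w\in F_0$ with $\bar w\ne1$.

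These relations include a set of defining relations for $B(m-1,n)$: the $n$-th powers of its periods if $m\ge3$, and $a_1^n$ if $m=2$. Thus elements of $F_0$ that are equal in $B$ are equal in $G_T$. Lemma 2.4 now gives $[U,b]\sim T^{\pm1}$ in $G_T$, and (3) finishes the proof. ∎

**Proposition 4.3.** *Let $u\in B_0$ be thick, and let $\mathcal O$ be the orbit of $T_u$. If $Z_u\notin\mathcal O$, then $\chi_{\mathcal O}(\tau_u)\ne1$.*

*Proof.* Write $\tau=\tau_u$, $T=T_u$, $Z=Z_u$ and $T'=\tau\cdot T$.

*Step 1: choice of $U$.* Let $E=\operatorname{per}(u)$ and $k=\operatorname{ex}(u)$. Applying $\rho$ shows that $u\sim\rho(E)^k$ in $B_0$, so $\operatorname{per}(\rho(E))=E$. By (1), deleting the letters $b^{\pm1}$ from $E$ cannot shorten it. Thus $E\in F_0$, and we may take $U=WE^kW^{-1}$ with $W\in F_0$. Define $f,g$ using this $U$.

*Step 2: $\mu(\tau,A)=1$ for $A\in\mathcal O\setminus\{T\}$.* In $G_A$ we have $[U,b]^n=1$, since $A\ne T$. The element $z$ of Lemma 4.1(a) satisfies $\bar z^2=\tau^{-1}(bub^{-1}u)$. So its period is $\tau^{-1}\cdot Z\notin\mathcal O$, and $z^n=1$ in $G_A$. Hence $gf(b)=b$ in $G_A$.

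In $G_{\tau\cdot A}$ we have $(bUb^{-1}U)^n=1$, since $Z\notin\mathcal O$. The element $t$ of Lemma 4.1(b) satisfies $\bar t^2=\tau([u,b])$. So its period is $T'\ne\tau\cdot A$, and $t^n=1$ in $G_{\tau\cdot A}$. Hence $fg(b)=b$ in $G_{\tau\cdot A}$. Now apply Lemma 3.4.

*Step 3: $f([U,b])$ is conjugate in $G_{T'}$ to an even power of $T'$.* Since $Z\ne T'$, Lemma 4.1(b) gives $t^2=f([U,b])$ in $G_{T'}$. Consider the composition
$$G_T\xrightarrow{\ f\ }G_{T'}\longrightarrow Q=G_{T'}/\langle\!\langle t^n\rangle\!\rangle.$$
It is onto, because $f$ fixes $F_0$ and $fg(b)=b$ in $Q$. It sends $[U,b]^n$ to $t^{2n}=1$, so by Lemma 4.2 it factors through $B$.

Therefore $Q$ satisfies the law $x^n=1$. This means that the normal closure of $t^n$ is $K_{T'}$. By Lemma 3.3, $t\sim(T')^j$ in $G_{T'}$ for some $j\ne0$. Thus
$$[U,f(b)]=t^2\sim(T')^{2j}\qquad\text{in }G_{T'}. \tag{6}$$

*Step 4: $\mu(\tau,T)\ne1$.* We have $T'=\operatorname{per}([u,\tau(b)])$, so $|T'|>|E|$ by Lemma 2.3. By Lemma 3.2(b), $E$ is a killed period of $G_{T'}$ and $T'$ is a spared one. Since $U\sim E^k$ and $L\le|k|<n/2$, we can apply (H3) to (6). It gives $2\le|2j|\le s<n-1$, so $2j\not\equiv\pm1\pmod n$.

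By (5) and (6), $\mu(\tau,T)$ is the class of $2j$. Together with Step 2, this gives $\chi_{\mathcal O}(\tau)=\mu(\tau,T)\ne1$. ∎

*Proof of Theorem B.* By (1) and abelianization, $\operatorname{per}(a_1)=a_1^{\pm1}$. So $u=a_1^{(n-1)/2}$ is thick. By (5), $T_u$ lies in $[B,B]$, whereas $Z_u$ and $a_1$ do not. Hence the orbit of $T_u$ does not contain $Z_u$ and is not $\mathcal O_{\rm prim}$. Proposition 4.3 gives $\chi(\sigma_u)=\chi(\tau_u)^{-1}\ne1$.

The power automorphism $a_1\mapsto u$ conjugates $\sigma_{a_1}$ to $\sigma_u$. So $\chi(\sigma_{a_1})\ne1$, and Corollary 3.5 finishes the proof. ∎

## 5. Infinitely many orbits: proof of Theorem A

Now let $m\ge3$, so that $a_1,a_2\in B_0$. We must distinguish orbits without knowing $\operatorname{Aut}(B)$. For non-trivial $x\in B$, put
$$\nu(x)=\min\{h(\theta(x)):\theta\in\operatorname{End}(B),\ \theta(x)\ne1\}.$$
This number is invariant under automorphisms. It is also unchanged when $x$ is replaced by another generator of $\langle x\rangle$. So $\nu$ is constant on each orbit in $\mathcal P$.

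Define words in two variables by
$$w_0(x,y)=[x,\,yx^Ly^{-1}]^L,\qquad w_{i+1}(x,y)=[w_i(x,y),\,x]^L,$$
and put $u_i=w_i(a_1,a_2)\in B_0$.

**Lemma 5.1.** *Every non-trivial value $v$ of $w_i$ in $B$ is thick and satisfies $h(v)>i$. Moreover, $u_i\ne1$.*

*Proof.* Suppose that $[x,yx^Ly^{-1}]\ne1$. If $x$ is not thick, then $0<|\operatorname{ex}(x)|<L$, so $x^L$ is thick because $L^2<n/2$. Thus at least one entry of the commutator is thick. Interchanging the entries inverts the commutator, so in either case Lemma 2.3 shows that $w_0(x,y)$ is thick. The first assertion now follows by induction from Lemma 2.3.

By (H2), both $a_1$ and $a_1^L$ have centralizer $\langle a_1\rangle$. If $a_2a_1^La_2^{-1}$ were in $\langle a_1\rangle$, it would equal $a_1^L$ by abelianization. This would force $a_2\in\langle a_1\rangle$, which is false. So $[a_1,a_2a_1^La_2^{-1}]\ne1$, and $u_0$ is thick by the first paragraph.

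If $u_i$ is thick, it is a non-trivial element of $[B,B]$, so it is not in $\langle a_1\rangle$. Then $[u_i,a_1]\ne1$, and $u_{i+1}$ is thick by Lemma 2.3. ∎

**Lemma 5.2.** *For $u=u_i$, we have $\nu(u)>i$ and $\nu(T_u)>\nu(u)\ge\nu(Z_u)$.*

*Proof.* Every endomorphic image of $u$ is a value of $w_i$, so $\nu(u)>i$. By (5), $\nu(T_u)=\nu([u,b])$ and $\nu(Z_u)=\nu(bub^{-1}u)$.

Suppose that $\theta([u,b])\ne1$. Then $\theta(u)$ is non-trivial, hence thick. Lemma 2.3 gives $h(\theta([u,b]))>h(\theta(u))\ge\nu(u)$. Thus $\nu(T_u)>\nu(u)$.

Now let $\theta$ realize the minimum $\nu(u)$. The endomorphism $\theta\rho$ sends $bub^{-1}u$ to $\theta(u)^2$. This element is non-trivial and has the same period as $\theta(u)$. Thus $\nu(Z_u)\le\nu(u)$. ∎

*Proof of Theorem A.* Let $\mathcal O_i$ be the orbit of $T_{u_i}$. By Lemma 5.2, $Z_{u_i}\notin\mathcal O_i$, and infinitely many of the $\mathcal O_i$ are distinct. By Proposition 4.3, every $\chi_{\mathcal O_i}$ is non-trivial.

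Each element of the image of $\chi$ has finite support, so this image is infinite. It is a countable abelian group of finite exponent. By Prüfer's theorem it is a direct sum of cyclic groups of prime-power order. Only finitely many primes occur, so for some prime $p$ infinitely many summands are $p$-groups. Hence the image maps onto $\bigoplus_{\mathbb N}\mathbb Z/p$.

By Corollary 3.5, the resulting epimorphism kills all tame automorphisms and factors through $\operatorname{Out}(B)$. ∎

## 6. Growth: proof of Theorem C

Clearly $\operatorname{gr}(\Phi_n)\le\operatorname{gr}(\Phi)$. We prove the opposite inequality. The initial reductions and the red and yellow colouring come from [CH].

### 6.1. Train tracks and quotient trees

Since $\operatorname{gr}(\Psi^k)=\operatorname{gr}(\Psi)^k$ in any finitely generated group, we may replace $\Phi$ by a power. By [BH, BFH] (see [CH, §3.5]), we may then represent $\Phi$ by a relative train track map $f\colon\Gamma\to\Gamma$ whose exponential strata are aperiodic and which fixes $f(v)$ for every vertex $v$.

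Let $\lambda$ be the largest Perron–Frobenius eigenvalue of a stratum. It is the spectral radius of the transition matrix of $f$, so $\lambda\ge\operatorname{gr}(\Phi)>1$. It suffices to prove $\operatorname{gr}(\Phi_n)\ge\lambda$.

Choose a stratum with eigenvalue $\lambda$. Replace $\Gamma$ by the component containing this stratum in the corresponding filtration element, as in [CH, §4.3]. This replaces $F$ by an invariant free factor. The Burnside quotient of a free factor is a retract of $B$, so growth rates of its conjugacy classes are unaffected. The chosen stratum is now the top one. Call its edges *red* and all other edges *yellow*.

Choose a maximal tree of $\Gamma$ containing a maximal tree of each yellow component. Use the resulting basis of $F$ to define the periods. The fundamental groups $Y_1,\dots,Y_k$ of the non-contractible yellow components are generated by disjoint subsets of this basis. Their conjugacy classes are permuted by $\Phi$ [BFH].

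Let $X$ be the tree obtained from the universal cover of $\Gamma$ by collapsing all yellow edges. Give red edges their Perron–Frobenius lengths, scaled to be at least $1$. Fix $\varphi\in\Phi$. Then $f$ induces a $\varphi$-equivariant map $X\to X$, still denoted $f$, which we take to be linear on edges.

Fix an edge of $X$, of length $D_0$. By the relative train track property, its image under $f^j$ is a geodesic $\ell_j\colon[0,\lambda^jD_0]\to X$, and
$$f(\ell_j(x))=\ell_{j+1}(\lambda x). \tag{7}$$

Let $N$ be the normal closure of $Y_1^n,\dots,Y_k^n$ in $F$. It is $\varphi$-invariant and is contained in $F^n$. As it is generated by elliptic elements, $X_n=X/N$ is a tree. The map $f$ descends to $X_n$. We need two facts about these trees.

**(i)** *There is a constant $C$, independent of $n$, such that any two points of $X_n$ with the same image under $f$ are at distance at most $C$.*

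Indeed, $\varphi$ permutes the non-trivial vertex stabilizers of $X$, and edge stabilizers are trivial. So there is a continuous $\varphi^{-1}$-equivariant map $f'\colon X\to X$. By cocompactness, $f'f$ moves points by a bounded amount, say at most $C/2$. Both maps descend to $X_n$, where the same bound holds.

**(ii)** *For large odd $n$, every $\ell_j$ projects to a geodesic of $X_n$.*

Backtracking can occur only if the corresponding reduced path in $\Gamma$ has a maximal yellow subpath that is a non-trivial loop representing an element of $N$. As observed in [CH, §4.2], the maximal yellow subpaths are tightened iterates of finitely many paths, namely the maximal yellow subpaths of the images of red edges. Their endpoints are fixed after one iteration. So those that are loops represent finitely many $\Phi$-orbits of non-trivial conjugacy classes.

A fixed non-trivial element of $F$ lies outside $F^n$ for all large odd $n$ [Ol, Corollary 17.1]. Since $F^n$ is characteristic, (ii) follows.

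From now on $n$ is large enough for (ii), and we also regard $\ell_j$ as a geodesic of $X_n$.

### 6.2. A uniform bound on repetitions

Call $(j,\delta,D)$ a *repetition* if $\delta,D>0$ and some element of $F$ sends $\ell_j(x)$ to $\ell_j(x+\delta)$ in $X_n$, for all $x$ in an interval of length $D$. Such an element is hyperbolic with translation length $\delta$. In particular, $\delta\ge1$.

**Lemma 6.1.** *There is a constant $M$, independent of $n$, such that $D\le M\delta$ for every repetition.*

*Proof.* Let $y\in F$ realize a repetition with $j\ge1$. By (7), the geodesics
$$x\mapsto\varphi^{-1}(y)\,\ell_{j-1}(x),\qquad x\mapsto\ell_{j-1}(x+\delta/\lambda)$$
have the same composition with $f$ on an interval of length $D/\lambda$. By (i), their corresponding endpoints are at most $C$ apart.

Since $X_n$ is a tree, a point of the first geodesic that is more than $C$ from both ends lies on the second. Since $f$ is injective on $\ell_{j-1}$, the two parametrizations agree at such a point. So $(j-1,\ \delta/\lambda,\ D/\lambda-2C)$ is a repetition, provided its last entry is positive.

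Put $C'=2C\lambda/(\lambda-1)$ and $M=\lambda(C'+D_0)$. Suppose that $D>M\delta$, and let $r$ be least with $\delta/\lambda^r<1$. Then $\delta/\lambda^r\ge1/\lambda$. After $i\le r$ applications of the step above, the last entry is at least $D/\lambda^i-C'>D_0$. In particular it is positive, and the first entry is not $0$, because $\ell_0$ has length $D_0$.

So all $r$ steps can be performed. They give a repetition whose middle entry is less than $1$, which is impossible. ∎

### 6.3. Conclusion

For some $j_0$, the geodesic $\ell_{j_0}$ in $X$ crosses two distinct edges in the same orbit of oriented edges. Let $w\in F$ carry the first to the second, and let $\delta_0$ be the shift.

By (7) and (ii), $\varphi^j(w)$ has translation length $\lambda^j\delta_0$ in both $X$ and $X_n$. Its axis has a fundamental segment contained in $\ell_{j+j_0}$.

Take $n$ large enough that $\bar w\ne1$ and $\varepsilon n>2M+4$. Fix $j$. Call a cyclically reduced word $W$ *admissible* if it is conjugate to $\varphi^j(w)$ in $F/N$ and has translation length $\lambda^j\delta_0$ in $X$. The cyclic reduction of $\varphi^j(w)$ is admissible. The axis in $X$ of an admissible word maps isometrically to its axis in $X_n$.

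**Claim.** *If $W$ is admissible, $E$ is a cyclically reduced word that is hyperbolic on $X$, and $E^r$ is a subword of a cyclic shift of $W$, then $r\le2M+3$.*

To see this, let $\delta$ be the translation length of $E$ in $X$. The axis of $W$ shares a segment of length $(r-1)\delta\le\lambda^j\delta_0$ with the axis of a conjugate of $E$. In $X_n$, this segment is covered by two translates of a subsegment of $\ell_{j+j_0}$. One of them contains at least half of it. If $r>3$, we obtain a repetition $(j+j_0,\ \delta,\ (r-3)\delta/2)$. Lemma 6.1 now proves the claim.

Let $A$ be the period of the image of $\varphi^j(w)$ in $B$. Choose an annular diagram of minimal type in which $p$ is labelled by an admissible word $W$ and $q$ by a power of $A$. It is tight.

Suppose that it has a cell, and let $E^{\pm n}$ be the label of the cell given by Lemma 2.2(b). By the claim, $E$ is elliptic on $X$. Being cyclically reduced, it is a word in the generators of a single $Y_i$.

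Cut off this cell and cyclically reduce the new label. In the circuit of $\Gamma$ representing $W$, this changes one yellow subpath by a loop in $Y_i^n$. So the conjugacy class in $F/N$ is unchanged, and the translation length in $X$ does not increase. It cannot decrease either, since it is at least the translation length in $X_n$. The new label is therefore admissible, contradicting minimality.

Thus there are no cells, and $W$ is a cyclic shift of $A^l$ for some $l$. By the claim, $|l|\le2M+3$. Translation length in $X$ is at most $c$ times word length, for a constant $c$ depending only on $X$ and the basis. By (1), the length of the conjugacy class in $B$ satisfies
$$\|\Phi_n^j(\bar w)\|\ \ge\ |A|\ =\ \frac{|W|}{|l|}\ \ge\ \frac{\delta_0}{c\,(2M+3)}\,\lambda^j .$$
This holds for every $j$, so $\operatorname{gr}(\Phi_n)\ge\lambda$. ∎

## References

[At] V. S. Atabekyan, *The groups of automorphisms are complete for free Burnside groups of odd exponents $n\ge1003$*, Internat. J. Algebra Comput. 23 (2013).

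[BFH] M. Bestvina, M. Feighn and M. Handel, *The Tits alternative for $\operatorname{Out}(F_n)$. I*, Ann. of Math. 151 (2000), 517–623.

[BH] M. Bestvina and M. Handel, *Train tracks and automorphisms of free groups*, Ann. of Math. 135 (1992), 1–51.

[Ch] E. A. Cherepanov, *Free semigroup in the group of automorphisms of the free Burnside group*, Comm. Algebra 33 (2005), 539–547.

[Co] R. Coulon, *Outer automorphisms of free Burnside groups*, Comment. Math. Helv. 88 (2013), 789–811.

[CH] R. Coulon and A. Hilion, *Growth and order of automorphisms of free groups and free Burnside groups*, Geom. Topol. 21 (2017); arXiv:1309.3981. Section numbers refer to the arXiv version.

[CS] R. Coulon and Z. Sela, *Equations in Burnside groups*, arXiv:2112.07409.

[NA] P. S. Novikov and S. I. Adian, *Infinite periodic groups I–III*, Izv. Akad. Nauk SSSR Ser. Mat. 32 (1968).

[Ol] A. Yu. Ol'shanskii, *Geometry of Defining Relations in Groups*, Kluwer, 1991.

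[OO] A. Yu. Olshanskii and D. V. Osin, *$C^\ast$-simple groups without free subgroups*, arXiv:1401.7300.

[Os] D. V. Osin, *Uniform non-amenability of free Burnside groups*, arXiv:math/0404073.
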